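\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\tsr}{{\mathrm{tsr}}}
\newcommand{\Lg}{{\mathrm{Lg}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\ee}{{\mathbf{e}}}
\newcommand{\ep}{\varepsilon}

\title{Stable rank and cancellation for inclusions of C*-algebras of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1 \in A \subset B$ be an inclusion of C*-algebras of index-finite type. We show that $\tsr(B) \leq \tsr(A)$ when $A$ is simple. In particular, stable rank one for a simple $A$ gives stable rank one, and hence cancellation, for $B$. Neither finite depth nor Property~(SP) is required. For arbitrary $A$ we show that $\tsr(B) \leq \tsr(A) + 1$, and that equality occurs for every finite value of $\tsr(A)$. Consequently, stable rank one passes to all crossed products of simple C*-algebras by finite groups. On the other hand, the crossed product of a nonsimple AF~algebra by $\Z/2\Z$ can fail to have cancellation. We also treat outer actions of~$\Z$.
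\end{abstract}

\maketitle

\section{Introduction}

The \emph{topological stable rank} $\tsr(A)$ of a unital C*-algebra $A$ is the least $n$ for which the left invertible columns are dense in $A^n$ \cite{Rf1}. Thus $\tsr(A) = 1$ means that the invertible elements are dense. In that case $A$ has \emph{cancellation}: projections over $A$ with the same class in $K_0(A)$ are Murray-von Neumann equivalent (Proposition~6.5.1 of~\cite{Bl1}). Blackadar asked whether crossed products of AF~algebras by finite groups have stable rank one (Question~8.2.3 of~\cite{Bl2}). The same question can be put for any inclusion $1 \in A \subset B$ of index-finite type with $\tsr(A) = 1$.

Jeong, Osaka, Phillips, and Teruya proved that $B$ has cancellation if, in addition, the inclusion has finite depth and $A$ is simple with Property~(SP), that is, every nonzero hereditary subalgebra of $A$ contains a nonzero projection (Theorem~4.6 of~\cite{JOPT}). Under hypotheses of the same kind, the bound $\tsr(B) \leq 2$ was obtained in \cite{OT} and~\cite{Os1}. Stable rank one for $B$ has been known under further assumptions, such as real rank zero for $B$ \cite{JOPT}, a tracial Rokhlin property \cite{Ar}, or $\mathcal{Z}$-stability of $B$ (Theorem~2.4 of~\cite{Os2}). The recent equivariant $\mathcal{Z}$-stability theorems of \cite{OAI} and~\cite{Ga} supply the last of these for crossed products of separable simple unital nuclear $\mathcal{Z}$-stable algebras by finite groups. They thus cover Blackadar's question for simple unital AF~algebras.

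Our main result, Theorem~\ref{T:Main}, is that
\[
\tsr(B) \leq \tsr(A)
\]
for every inclusion $1 \in A \subset B$ of index-finite type with $A$ simple. Moreover, $\tsr(B) = 1$ if and only if $\tsr(A) = 1$. This removes finite depth and Property~(SP) from the theorem of~\cite{JOPT}, and strengthens its conclusion from cancellation to stable rank one. There is no separability, nuclearity, comparison, or outerness assumption.

As a corollary, the crossed product of any simple C*-algebra of stable rank one, unital or not, by any action of a finite group has stable rank one (Theorem~\ref{T:Gp}). Simplicity cannot be dropped, even for cancellation. Example~\ref{E:AF} is an action of $\Z/2\Z$ on a unital AF~algebra whose crossed product does not have cancellation. So Blackadar's question has a negative answer for general AF~algebras.

For nonsimple $A$, the estimate in Theorem~2.2 of~\cite{JOPT} is $\tsr(B) \leq \tsr(A) + m - 1$, where $m$ is the size of a quasi-basis. We prove in Theorem~\ref{T:General} that
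\[
\tsr(B) \leq \tsr(A) + 1,
\]
whatever the index. Theorem~\ref{T:Sharp} shows that this is attained for every finite value of $\tsr(A)$.

There are two main ingredients. The first, in Section~\ref{S:tsr}, is a criterion which bounds the stable rank of $B$ using a single nonzero element $c \in B$. It combines elementary matrices with R{\o}rdam's method of approximation by zero divisors~\cite{Ro}. The second, in Section~\ref{S:Index}, is the existence of nonzero elements $c$ with $B c = A c$. On such an element $B$ looks like $A$, so the criterion can be checked in $A$.

\section{Topological stable rank}\label{S:tsr}

Ideals are closed and two-sided. For a unital C*-algebra $B$ we regard elements of $B^n$ as columns, with norm $\|x\| = \|x^* x\|^{1/2}$, and write $\ee$ for the column with entries $1, 0, \ldots, 0$. The set $\Lg_n(B)$ of left invertible columns consists of those $x$ for which $x^* x$ is invertible. It is open. If $\varphi x = 1$ for a row $\varphi$, then $y = (1 + (y - x)\varphi) x$ for all $y \in B^n$. Hence the components of $\Lg_n(B)$ are the orbits of the identity component $\GL_n(B)_0$ of $\GL_n(B)$.

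The stable rank of a nonunital algebra is that of its unitization. Stable rank does not increase on passing to quotients or ideals, and the condition $\tsr \leq n$ passes to direct limits (Theorems 4.3, 4.4, and~5.1 of~\cite{Rf1}).

\begin{dfn}\label{D:Sub}
Let $B$ be a unital C*-algebra, let $c, r \in B$, and let $n \geq 1$. We say that $c$ is \emph{$n$-subordinate to $r$ in $B$} if the set of $z \in B^n$ such that
\begin{equation}\label{Eq:Sub}
c \in B r z_1 c + B z_2 c + \cdots + B z_n c
\end{equation}
is dense in $B^n$.
\end{dfn}

This property passes to quotients. An element which is $n$-subordinate to $1$ is $(n+1)$-subordinate to $0$.

The perturbation in the next proof is modeled on the one used for hereditary subalgebras in~\cite{BP}.

\begin{lem}\label{L:Sub}
Let $1 \in A \subset B$ be an inclusion of unital C*-algebras with $\tsr(A) \leq n$. If $a \in A$ and $c \in B$ satisfy $a c = c$ and $B c = A c$, then $c$ is $n$-subordinate to $a$ in $B$.
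\end{lem}

\begin{proof}
Let $z \in B^n$, and choose $k \in A^n$ with $z c = (\ee + k) c$. There are arbitrarily small $\delta \in A^n$ with $\ee + \delta + k a \in \Lg_n(A)$. Put
\[
g = 1 + \delta \ee^* \in \GL_n(A), \qquad k' = g^{-1} k, \qquad z' = z + k' - k.
\]
Then $z' \to z$ as $\delta \to 0$. The column $\ee + k' a = g^{-1}(\ee + \delta + k a)$ has a left inverse $\varphi = (\varphi_1, \ldots, \varphi_n)$. Since $\varphi_1 = 1 - \varphi k' a$, we have $a \varphi_1 \in A a$. Also $z' c = (\ee + k' a) c$, so $a \varphi z' c = a c = c$. Thus $z'$ satisfies~(\ref{Eq:Sub}) with $r = a$.
\end{proof}

\begin{lem}\label{L:Move}
Suppose that $c$ is $n$-subordinate to $a$ in $B$, and that $a v r w = a$ with $v, r, w \in B$. Then $c$ is $n$-subordinate to $r$ in $B$.
\end{lem}

\begin{proof}
Given $z$, choose a small $\delta \in B^n$ such that the column with entries $v r z_1 + \delta_1$, $z_2 + \delta_2, \ldots, z_n + \delta_n$ satisfies~(\ref{Eq:Sub}) for $a$. Since $a v r (z_1 + w \delta_1) = a (v r z_1 + \delta_1)$, the column with entries $z_1 + w \delta_1$, $z_2 + \delta_2, \ldots, z_n + \delta_n$ satisfies~(\ref{Eq:Sub}) for $r$.
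\end{proof}

For an ideal $J$ of $B$, let $\Gamma_n(J) \subset \GL_n(B)_0$ be the group generated by the matrices $1 + N$ with $N \in M_n(J)$ and $N^2 = 0$.

\begin{prp}\label{P:Key}
Let $c$ be $n$-subordinate to $r$ in $B$, let $J$ be the ideal generated by $c$, and let $f \in B$ satisfy $r f = 0$. Then for every $x \in \ee + J^n$, the column $x f$ is in the closure of $\Gamma_n(J) \ee f$.
\end{prp}

\begin{proof}
Call this closure $\Omega$. Let $t \in B$, and first let $z \in B^n$ satisfy~(\ref{Eq:Sub}). Then $\varphi z c = c$ for some row $\varphi = (b_1 r, b_2, \ldots, b_n)$. Note that $\varphi \ee f = b_1 r f = 0$. The row $\psi = t \ee^* - t z_1 \varphi$ therefore satisfies
\[
\psi z c = 0 \qquad \text{and} \qquad \psi \ee f = t f.
\]
So $N = z c \psi \in M_n(J)$ has square zero, and $(1 + N) \ee f = \ee f + z c t f$. By density, $\ee f + z c t f \in \Omega$ for all $z \in B^n$.

For $g \in \Gamma_n(J)$ we now get
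\[
g \ee f + z c t f = g \big( \ee f + (g^{-1} z) c t f \big) \in g \Omega = \Omega.
\]
Hence $\Omega + z c t f \subset \Omega$ for all $z \in B^n$ and $t \in B$. Finite sums of columns $z c t$ are dense in $J^n$, so $\ee f + J^n f \subset \Omega$.
\end{proof}

\begin{thm}\label{T:Crit1}
Let $B$ be a unital C*-algebra. Suppose that every nonzero quotient of $B$ has a nonzero element which is $n$-subordinate to $1$ in that quotient. Then $\Lg_{n+1}(B)$ is connected and dense in $B^{n+1}$.
\end{thm}

\begin{proof}
Let $\Omega$ be the closure of $\GL_{n+1}(B)_0 \ee$. It is enough to show that $\Omega = B^{n+1}$. For an ideal $J$, the conditions $\ee + J^{n+1} \subset \Omega$ and $\Omega + J^{n+1} \subset \Omega$ are equivalent, because $g \ee + y = g(\ee + g^{-1} y)$. The second condition passes to closed sums of ideals, so there is a largest ideal $J$ satisfying them.

Suppose $J \neq B$. Choose a nonzero $c \in B/J$ which is $(n+1)$-subordinate to $0$. Let $K \supsetneq J$ be the preimage of the ideal it generates, and let $x \in \ee + K^{n+1}$. By Proposition~\ref{P:Key} with $r = 0$ and $f = 1$, the image of $x$ in $(B/J)^{n+1}$ is in the closure of $\GL_{n+1}(B/J)_0 \ee$. Elements of $\GL_{n+1}(B/J)_0$ lift to $\GL_{n+1}(B)_0$. So $x$ is in the closure of $\GL_{n+1}(B)_0 \ee + J^{n+1}$, and hence in $\Omega$. This contradicts the maximality of $J$.
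\end{proof}

\begin{thm}\label{T:Crit2}
Let $I$ be a simple ideal in a unital C*-algebra $B$. Suppose that for every nonzero $r \in I_+$ some nonzero $c \in I$ is $n$-subordinate to $r$ in $B$. Then $\tsr(I) \leq n$.
\end{thm}

\begin{proof}
Let $C = I + \C 1$ and let $x \in C^n$. We approximate $x$ by elements of $\Lg_n(C)$. After a small perturbation and multiplication by an invertible scalar matrix, we may assume that $x \in \ee + I^n$. We may also assume that $x^* x$ is not invertible.

Let $0 < \ep < 1$. Then $r = (\ep - x^* x)_+$ is a nonzero element of $I$. Let $f = \chi(x^* x)$, where $\chi \colon [0, \infty) \to [0, 1]$ is continuous, vanishes on $[0, \ep]$, and equals $1$ on $[2\ep, \infty)$. Then $r f = 0$ and $\|x - x f\| \leq \sqrt{2 \ep}$. Every nonzero element of $I$ generates $I$. So, by Proposition~\ref{P:Key}, $x f$ is a limit of columns $g \ee f$ with $g \in \Gamma_n(I) \subset \GL_n(C)$. Finally, $g \ee (f + \delta) \in \Lg_n(C)$ for all $\delta > 0$.
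\end{proof}

\section{Inclusions of C*-algebras of finite index}\label{S:Index}

Following Watatani~\cite{Wa}, an inclusion $1 \in A \subset B$ has \emph{index-finite type} if there are a faithful conditional expectation $E \colon B \to A$ and $u_1, \ldots, u_m \in B$ such that $b = \sum_j E(b u_j) u_j^*$ for all $b \in B$. The pairs $(u_j, u_j^*)$ form a \emph{quasi-basis}. In this section we need only the following weaker property, which passes to quotients of $B$.

\begin{dfn}
An inclusion $1 \in A \subset B$ of unital C*-algebras is \emph{module-finite} if $B = A v_1 + \cdots + A v_m$ for some $v_1, \ldots, v_m \in B$.
\end{dfn}

Throughout this section, $1 \in A \subset B$ is module-finite, with generators $v_1, \ldots, v_m$. Taking adjoints gives $B = \sum_j v_j^* A$.

We use Kadison's transitivity theorem in the following form (Theorem~2.8.3 of~\cite{Di}). Given finitely many pairwise inequivalent irreducible representations, and a linear map from a finite dimensional subspace of each representation space into that space, a single element of the algebra implements all of these maps.

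The first lemma is close to a result of Halpern~\cite{Ha}.

\begin{lem}\label{L:Cyclic}
Let $B$ act irreducibly on an infinite dimensional Hilbert space $H$. Then there is a unit vector $\eta$ with $A \eta = H$.
\end{lem}

\begin{proof}
Fix a nonzero $\xi \in H$. Then $H = B \xi = \sum_j A v_j \xi$. By the open mapping theorem, there is $M$ such that $\|T\| \leq M \sum_j \|T v_j \xi\|$ for every operator $T$ commuting with $A$. So the commutant of $A$ contains no infinite sequence of nonzero orthogonal projections, and is therefore finite dimensional. Thus $H = \bigoplus_{i=1}^s H_i^{m_i}$, where the $H_i$ carry pairwise inequivalent irreducible representations of $A$ and the $m_i$ are finite.

If $\zeta$ is a nonzero vector in a copy of $H_i$, then $H = B \zeta = \sum_j v_j^* A \zeta$. So each $H_i$ is infinite dimensional. Choose a unit vector $\eta$ whose $m_i$ components in $H_i$ are linearly independent for each $i$. Transitivity gives $A \eta = H$.
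\end{proof}

The next lemma turns an excision estimate of the kind in~\cite{AAP} into an exact equality.

\begin{lem}\label{L:BcAc}
Let $\eta$ be a unit vector in a unital representation of $B$, with $B \eta = A \eta$. Let $a_0 \in A$ satisfy $0 \leq a_0 \leq 1$ and $a_0 \eta = \eta$. Then there is a positive $c \in \overline{a_0 B a_0}$ such that $c \eta = \eta$ and $B c = A c$.
\end{lem}

\begin{proof}
By the open mapping theorem, there is $M$ such that each $b \in B$ can be written as $\sum_j x_j v_j$ with $x_j \in A$ and $\|x_j\| \leq M \|b\|$. Choose $t_j \in A$ such that $y_j = v_j - t_j$ annihilates $\eta$. Choose $\lambda > 0$ such that $h = \lambda \sum_j y_j^* y_j \leq 1$, and put $k = a_0 (1 - h) a_0$. Then $0 \leq k \leq 1$ and $k \eta = \eta$. Moreover,
\[
h \leq 2 a_0 h a_0 + 2 (1 - a_0) h (1 - a_0) \leq 2 a_0 h a_0 + 2 (1 - a_0^2) = 2 (1 - k).
\]
Choose continuous $\chi_1, \chi_2 \colon [0,1] \to [0,1]$, supported in $[1 - \delta, 1]$, with $\chi_1 \chi_2 = \chi_2$ and $\chi_2(1) = 1$. Put $d = \chi_1(k)$ and $c = \chi_2(k)$. Then $d c = c$, $c \eta = \eta$, and $\|y_j d\|^2 \leq 2 \delta / \lambda$. Take $\delta \in (0,1)$ so small that $\|y_j d\| \leq (2 m M)^{-1}$ for all $j$.

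For $b = \sum_j x_j v_j$ as above, we have $b c = a c + b' c$, where
\[
a = \sum_j x_j t_j \in A \qquad \text{and} \qquad b' = \sum_j x_j y_j d.
\]
Here $\|a\| \leq M \|b\| \sum_j \|t_j\|$ and $\|b'\| \leq \frac{1}{2} \|b\|$. Repeat with $b'$ in place of $b$, and so on. The resulting elements of $A$ form a norm convergent series, whose sum $\tilde{a}$ satisfies $b c = \tilde{a} c$.
\end{proof}

In~\cite{JOPT}, finite depth is used to find elements of $A$ below a given element of $B$, by way of Izumi's outerness theorem~\cite{Iz1}. Izumi later obtained outerness without finite depth~\cite{Iz2}. We argue directly, since we need to find $c$ at the same time.

\begin{prp}\label{P:Small}
Let $I$ be a simple ideal of $B$ which is not isomorphic to the compact operators on any Hilbert space. Suppose that $A \cap I$ contains an approximate identity for $I$. Then for every nonzero $r \in I_+$ there are $a \in A$, elements $v, w \in B$, and a nonzero $c \in I$, such that
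\[
a v r w = a, \qquad a c = c, \qquad B c = A c.
\]
\end{prp}

\begin{proof}
In an irreducible representation of $B$ which does not vanish on $I$, every nonzero element of $I$ has infinite rank. Fix such a representation, on $H$, and let $\eta$ be as in Lemma~\ref{L:Cyclic}. Put $L = \{ b \in A \colon b \eta = 0 \}$. The weak* closure of $L$ in $A^{**}$ has the form $A^{**} (1 - p)$, where the projection $1 - p$ is the limit of an increasing approximate identity of $L \cap L^*$. We regard $A^{**}$ as a subalgebra of $B^{**}$.

As Banach spaces, $A/L \cong H$, so $A^{**} p \cong (A/L)^{**}$ is reflexive. The second adjoint of a surjection is surjective, so $B^{**} = \sum_j v_j^* A^{**}$. Hence $B^{**} p = \sum_j v_j^* A^{**} p$ is reflexive. So $p B^{**} p$ is a reflexive C*-algebra, and is therefore finite dimensional. Thus $p$ is a finite sum of minimal projections of $B^{**}$. It follows that there are pairwise inequivalent irreducible representations $\pi_1, \ldots, \pi_l$ of $B$, extended normally to $B^{**}$, such that each $\pi_i(p)$ has finite nonzero rank and $\bigoplus_i \pi_i$ is faithful on $p B^{**} p$.

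By Cohen's factorization theorem, $H = (A \cap I) H = (A \cap I) \eta$. So some $b \in A \cap I$ satisfies $1 - b \in L$, which gives $b p = p$. Thus no $\pi_i$ vanishes on $I$, and each $\pi_i(r)$ has infinite rank. By transitivity, there is $x \in B$ such that $\pi_i(r x)$ is injective on the range of $\pi_i(p)$ for every $i$. Put $y = x^* r x$. Then $p y p \geq \gamma p$ for some $\gamma > 0$.

We claim that $y + h$ is invertible for some positive $h \in L$. Otherwise, the sets of states of $B$ vanishing on $y + h$, for positive $h \in L$, are compact and have the finite intersection property. A state $\omega$ in their intersection satisfies $\omega(y) = 0$ and $\omega(1 - p) = 0$. But then $\omega(y) = \omega(p y p) \geq \gamma$, a contradiction. This proves the claim.

Choose $\delta > 0$ so small that $s = y + (h - \delta)_+$ is invertible. Choose continuous $\chi, \chi_0 \colon [0, \infty) \to [0, 1]$, vanishing on $[\delta, \infty)$, with $\chi \chi_0 = \chi_0$ and $\chi_0(0) = 1$. Put $a = \chi(h)$ and $a_0 = \chi_0(h)$. Then $a y = a s$, so $a v r w = a$ with $v = x^*$ and $w = x s^{-1}$. In particular $a \in I$. Since $a_0 \eta = \eta$, Lemma~\ref{L:BcAc} gives a nonzero $c \in \overline{a_0 B a_0}$ with $B c = A c$. Finally, $c = a c \in I$.
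\end{proof}

The last lemma of this section is needed only for nonsimple algebras.

\begin{lem}\label{L:Fd}
Suppose that $B \neq 0$, that all irreducible representations of $B$ are finite dimensional, and that $\tsr(A) \leq n$. Then some nonzero element of $B$ is $n$-subordinate to $1$.
\end{lem}

\begin{proof}
The spectrum of $B$ is a Baire space, and the representations of dimension at most $k$ form a closed subset (3.4.13 and~3.6.3 of~\cite{Di}). Taking the least $k$ for which this set has nonempty interior, we find a nonzero $k$-homogeneous ideal. Such algebras are locally trivial~\cite{Fe}, so $B$ has an ideal $C_0(U, M_k)$ with $U \neq \varnothing$. Each $b \in B$ defines a continuous function $t \mapsto b(t)$ on $U$. For compact $Z \subset U$, restriction maps $B$ onto $C(Z, M_k)$. Let $A_Z$ be the image of $A$, and put $A(t) = \{ a(t) \colon a \in A \}$.

Choose $t_0 \in U$ with $\dim A(t_0)$ maximal. Lifting matrix units, we find a compact neighborhood $Z$ of $t_0$ and a unital subalgebra $F \subset A_Z$ which maps isomorphically onto $A(t_0)$. After shrinking $Z$, evaluation at each $t \in Z$ is injective on $F$. By maximality, $F(t) = A(t)$ for all $t \in Z$. Let $(e_{ij})_{1 \leq i, j \leq d}$ be matrix units for a simple summand of $F$, so that $d \leq k$. Put
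\[
q = \sum_i e_{ii} \qquad \text{and} \qquad C = \{ h \in C(Z) \colon h e_{11} \in A_Z \}.
\]
Checking pointwise, $q$ is central in $A_Z$ and $e_{11} A_Z e_{11} = C e_{11}$. Hence $q A_Z \cong M_d(C)$ and $e_{11} A_Z = \sum_j C e_{1j}$. Therefore $e_{11} C(Z, M_k) = \sum_{j, l} C e_{1j} v_l$. The pointwise trace maps this $C$-module onto $C(Z)$, so $C \subset C(Z)$ is module-finite.

Lemma~\ref{L:BcAc}, applied to evaluation at $t_0$, gives $h \in C(Z)_+$ with $h(t_0) = 1$ and $C(Z) h = C h$. So $C$ restricts onto $C(Y)$, where $Y = \{ t \in Z \colon h(t) \geq \frac12 \}$ is a neighborhood of $t_0$. Thus $C(Y, M_d)$ is a quotient of $A$, and has stable rank at most $n$. Looking at first columns, we see that the nowhere vanishing functions are dense in $C(Y, \C^{d n})$, and hence in $C(Y, \C^{k n})$.

Let $e \in M_k$ be a rank one projection. Let $c \in C_0(U, M_k)$ be the product of $e$ and a nonzero scalar function supported in $Y$. For a dense set of $z \in B^n$, the column $z(t) e$ is nonzero for all $t \in Y$. For such $z$ there are $b_j \in B$ with $\sum_j b_j(t) z_j(t) e = e$ for all $t \in Y$. Then $\sum_j b_j z_j c = c$.
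\end{proof}

\section{Stable rank and cancellation for inclusions}

We begin with the estimate which holds without simplicity.

\begin{thm}\label{T:General}
Let $1 \in A \subset B$ be a module-finite inclusion, for example one of index-finite type. Then $\tsr(B) \leq \tsr(A) + 1$. Moreover, $\Lg_{n+1}(B)$ is connected whenever $n \geq \tsr(A)$.
\end{thm}

\begin{proof}
Let $n \geq \tsr(A)$. Every quotient of $B$ is module-finite over the image of $A$, and this image has stable rank at most $n$. By Theorem~\ref{T:Crit1}, it therefore suffices to show that if $B \neq 0$, then some nonzero $c \in B$ is $n$-subordinate to $1$. If $B$ has an infinite dimensional irreducible representation, this follows from Lemmas \ref{L:Cyclic}, \ref{L:BcAc}, and~\ref{L:Sub}, with $a_0 = a = 1$. Otherwise it is Lemma~\ref{L:Fd}.
\end{proof}

\begin{prp}\label{P:Simple}
Let $1 \in A \subset B$ be module-finite. Let $I$ be a simple ideal of $B$ such that $A \cap I$ contains an approximate identity for $I$. Then $\tsr(I) \leq \tsr(A)$. In particular, if $B$ is simple then $\tsr(B) \leq \tsr(A)$.
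\end{prp}

\begin{proof}
We may assume that $n = \tsr(A)$ is finite. Algebras of compact operators have stable rank one, so we may also assume that Proposition~\ref{P:Small} applies. Given a nonzero $r \in I_+$, let $a, v, w, c$ be as there. Then $c$ is $n$-subordinate to $a$ by Lemma~\ref{L:Sub}, and hence to $r$ by Lemma~\ref{L:Move}. Now apply Theorem~\ref{T:Crit2}.
\end{proof}

We can now prove the main result.

\begin{thm}\label{T:Main}
Let $1 \in A \subset B$ be an inclusion of unital C*-algebras of index-finite type, with a quasi-basis of $m$ elements. If $A$ is simple, then
\[
\tsr(B) \leq \tsr(A) \leq m (\tsr(B) - 1) + 1.
\]
In particular, $\tsr(A) = 1$ if and only if $\tsr(B) = 1$, and in that case $B$ has cancellation.
\end{thm}

\begin{proof}
By Theorem~3.3 of~\cite{Iz1}, $B$ is a finite direct sum of simple unital C*-algebras. Each summand is module-finite over the image of $A$ in it. So Proposition~\ref{P:Simple} gives the first inequality.

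For the second, let $B_2$ be the basic construction. By~\cite{Wa}, the inclusion $B \subset B_2$ has index-finite type, and $B_2 \cong p M_m(A) p$ for the nonzero projection $p = (E(u_i^* u_j))_{i,j}$. Thus $B_2$ is simple, and Proposition~\ref{P:Simple} gives $\tsr(B_2) \leq \tsr(B)$. The stable rank of a unital C*-algebra is at most that of any full corner (Theorem~4.5 of~\cite{Bl3}). Using also Theorem~6.1 of~\cite{Rf1}, we get
\[
\left\lceil \frac{\tsr(A) - 1}{m} \right\rceil + 1 = \tsr(M_m(A)) \leq \tsr(B_2) \leq \tsr(B). \qedhere
\]
\end{proof}

\section{Stable rank and cancellation for crossed products}

We first consider finite groups. We then turn to actions of $\Z$, and use what we prove about them to show that Theorem~\ref{T:General} is sharp.

\begin{thm}\label{T:Gp}
Let $\alpha$ be an action of a finite group $G$ on a C*-algebra $A$, not necessarily unital. Then $\tsr(A \rtimes_\alpha G) \leq \tsr(A) + 1$. If $A$ is simple, then $\tsr(A \rtimes_\alpha G) \leq \tsr(A)$.
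\end{thm}

\begin{proof}
Let $A^+$ be $A$ with a unit adjoined. The inclusion $A^+ \subset A^+ \rtimes_\alpha G$ is module-finite, and the larger algebra contains $A \rtimes_\alpha G$ as an ideal. So the first statement follows from Theorem~\ref{T:General}.

If $A$ is simple, then $A \rtimes_\alpha G$ is a finite direct sum of simple ideals (Theorem~3.1 of~\cite{Rf2}). Let $I$ be one of them, and let $B$ be the quotient of $A^+ \rtimes_\alpha G$ by the sum of the others. Then $B$ is module-finite over the image of $A^+$. The image of $A$ lies in $I$ and contains an approximate identity for $I$. So $\tsr(I) \leq \tsr(A)$ by Proposition~\ref{P:Simple}.
\end{proof}

Example~8.2.1 of~\cite{Bl2} shows that stable rank one can be lost when $A$ is not simple. In the next example $A$ is AF, so it has stable rank one and Property~(SP), and even cancellation is lost.

\begin{exa}\label{E:AF}
There is an action $\alpha$ of $G = \Z/2\Z$ on a unital AF~algebra $A$ such that $A \rtimes_\alpha G$ does not have cancellation.

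The construction in~\cite{Bl2} gives a unital direct limit $C$ of circle algebras with $K_1(C) \neq 0$, and an automorphism $\beta$ of order two such that $C \rtimes_\beta G$ is AF. Let $J$ be the stabilization of the universal UHF~algebra, so that $K_0(J) = \mathbb{Q}$. Since $K_1(C)$ is torsion free, there is a nonzero homomorphism $K_1(C) \to K_0(J)$. By the Universal Coefficient Theorem (Section~23 of~\cite{Bl1}), it is the index map of an extension
\[
0 \longrightarrow J \longrightarrow T \stackrel{\rho}{\longrightarrow} C \longrightarrow 0.
\]
Put $S = \{ (s, t) \in T \oplus T \colon \rho(t) = \beta(\rho(s)) \}$, and let $G$ act on $S$ by the flip $\gamma$. The map $(s, t) \mapsto \rho(s)$ is an equivariant surjection onto $C$, with kernel $J \oplus J$. So $A = S^+ \rtimes_\gamma G$ has a composition series with subquotients $M_2(J)$, $C \rtimes_\beta G$, and $\C^2$. Extensions of AF~algebras by AF~algebras are AF, so $A$ is AF. For the dual action $\alpha$, Takai duality gives $A \rtimes_\alpha G \cong M_2(S^+)$.

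The index map $K_1(C) \to K_0(J \oplus J)$ for $S$ is nonzero, since its first coordinate is the index map for $T$. By exactness, there are projections $p, q \in J \oplus J$ whose classes differ in $K_0(J \oplus J)$ but agree in $K_0(S^+)$. A partial isometry from $p$ to $q$ would lie in the ideal $J \oplus J$, so there is none. Thus $M_2(S^+)$ does not have cancellation. Its stable rank is $2$, by Theorem~\ref{T:Gp}.
\end{exa}

For positive elements, write $b \precsim r$ for Cuntz subequivalence. In that case, for each $\ep > 0$, the element $(b - \ep)_+$ has the form $x r x^*$. Functional calculus then gives
\begin{equation}\label{Eq:Cuntz}
\chi(b) v r w = \chi(b) \quad \text{for some $v$ and $w$, whenever $\chi$ vanishes near $0$.}
\end{equation}
We consider the following condition on $\alpha \in \Aut(A)$.
\begin{itemize}
\item[$(*)$] For every nonzero $a \in A_+$ there is a nonzero $b \in A_+$ such that $b \precsim \alpha^k(a)$ for all $k \in \Z$.
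\end{itemize}
The next proof adapts the division algorithm in Theorem~7.1 of~\cite{Rf1}.

\begin{lem}\label{L:Euclid}
Let $A$ be an infinite dimensional simple unital C*-algebra with $\tsr(A) \leq n$, and let $\alpha \in \Aut(A)$ satisfy~$(*)$. Then for every nonzero $a \in A_+$, some nonzero $c \in A$ is $n$-subordinate to $a$ in $B = A \rtimes_\alpha \Z$.
\end{lem}

\begin{proof}
Nonzero hereditary subalgebras of $A$ are infinite dimensional. So there are nonzero positive $a_0, a_1 \in A a$, and $d_0, d_1 \in A$, with $a_i d_j = \delta_{ij} a_i$. Put $a_2 = \cdots = a_n = 1$. By simplicity and~$(*)$, there is a nonzero $b \in A_+$ with $b \precsim \alpha^k(a_i)$ for $i = 0, 1$ and all $k$. Let $c$ and $c'$ be nonzero functions of $b$, vanishing near $0$, with $c' c = c$. Using (\ref{Eq:Cuntz}) for $c'$, and Lemmas \ref{L:Sub} and~\ref{L:Move} inside $A$, we get for every $k \in \Z$:
\begin{enumerate}
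\item $c$ is $n$-subordinate to $\alpha^{-k}(a_1)$ in $A$.
\item There is $w_k \in A$ with $c \in A \alpha^{-k}(a_0) w_k c$.
\end{enumerate}

Let $X$ be the set of $(z_0, \ldots, z_n) \in B^{n+1}$ such that $c \in \sum_{j=0}^n B a_j z_j c$. We claim that $X$ is dense. Let $W$ be the complement of its closure. The operations
\[
z_i \mapsto z_i + \sum_{j \neq i} t_j a_j z_j, \qquad t_j \in B,
\]
are homeomorphisms preserving $X$, so they preserve $W$. Let $u$ be the standard unitary of $B$, and put $P[l, k] = \sum_{i=l}^k u^i A c$. If $W \neq \varnothing$, choose $z \in W$ and $l \leq k$ such that $z_j c \in P[l, k]$ for all $j$, with $k - l$ as small as possible.

Write the term of degree $k$ in $z_j c$ as $u^k y_j c$. By~(1), after perturbing $z_1, \ldots, z_n$ by small elements of $u^k A$, we have $c = \sum_{j=1}^n b_j \alpha^{-k}(a_j) y_j c$ with $b_j \in A$. Then $q = \sum_{j=1}^n b_j u^{-k} a_j z_j$ satisfies $q c \in c + P[l - k, -1]$. If $k = l$, this says that $q c = c$, so $z \in X$, which is impossible. Hence $k > l$. We now make three changes, staying in $W$.
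\begin{itemize}
\item Add $u^k (w_k - y_0) q$ to $z_0$. The term of degree $k$ in $z_0 c$ becomes $u^k w_k c$. By~(2), there is then $q' \in B a_0 z_0$ with $q' c \in c + P[l - k, -1]$.
\item Subtract $u^k y_j q'$ from $z_j$ for $1 \leq j \leq n$. Now $z_j c \in P[l, k - 1]$ for these $j$.
\item Repeat the construction of $q$, with its small perturbation, in degree $k - 1$. This gives $q'' \in \sum_{j=1}^n B a_j z_j$ with $q'' c \in c + P[l - k + 1, -1]$. Subtract $u^k w_k q''$ from $z_0$.
\end{itemize}
Now $z_j c \in P[l, k - 1]$ for all $j$, contradicting minimality. This proves the claim.

Given $z \in B^n$, choose small $\delta_0, \ldots, \delta_n$ such that
\[
(z_1 + \delta_0, \, z_1 + \delta_1, \, z_2 + \delta_2, \ldots, z_n + \delta_n) \in X.
\]
Put $z_1' = z_1 + d_0 \delta_0 + d_1 \delta_1$, and $z_j' = z_j + \delta_j$ for $j \geq 2$. For $i = 0, 1$ we have $a_i (z_1 + \delta_i) = a_i z_1' \in B a z_1'$. So $z'$ satisfies~(\ref{Eq:Sub}) with $r = a$.
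\end{proof}

\begin{thm}\label{T:Z}
Let $A$ be a simple unital C*-algebra. Let $\alpha \in \Aut(A)$ satisfy~$(*)$, and suppose that $\alpha^k$ is outer for all $k \neq 0$. Then $\tsr(A \rtimes_\alpha \Z) \leq \tsr(A)$.
\end{thm}

\begin{proof}
Outerness forces $A$ to be infinite dimensional. By Theorem~3.1 and Lemma~3.2 of~\cite{Ki}, the crossed product is simple, and for each nonzero positive $r$ in it there is a nonzero $b \in A_+$ with $b \precsim r$. By~(\ref{Eq:Cuntz}), there is a nonzero $a \in A_+$ with $a v r w = a$ for some $v$ and $w$. Now apply Lemma~\ref{L:Euclid}, Lemma~\ref{L:Move}, and Theorem~\ref{T:Crit2}.
\end{proof}

\begin{rmk}
Suppose that $\tsr(A) = 1$, that $A$ has Property~(SP), and that $\alpha_* = \id$ on $K_0(A)$. Then $(*)$ holds, with $b$ any nonzero projection in $\overline{a A a}$. So the cancellation in Theorem~5.3 of~\cite{JOPT} also improves to stable rank one. Condition~$(*)$ holds as well if $\alpha$ is approximately inner, with $b = a$. It holds for every $\alpha$ if the Cuntz semigroup of $A$ is almost unperforated: choose $N$ with $[1] \leq N [a]$, and $b \neq 0$ with $(N + 1)[b] \leq [1]$. We do not know whether $(*)$ can be omitted from Theorem~\ref{T:Z}.
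\end{rmk}

For $n = 1$, results like the following are in \cite{NOP} and~\cite{ABPP}.

\begin{lem}\label{L:Path}
Let $D$ be a unital C*-algebra. If $\tsr(C([0,1], D)) \leq n$, then $\Lg_n(D)$ is connected. The converse holds if $D$ is simple and infinite dimensional and $\tsr(D) \leq n$.
\end{lem}

\begin{proof}
For the first statement, approximate the segment joining two elements of the open set $\Lg_n(D)$.

For the converse, let $x_0, x_1 \in \Lg_n(D)$ satisfy $\|x_0 - x_1\| < \ep$. We show that they are joined by a path in $\Lg_n(D)$ which stays within $4 \ep$ of $x_0$. This suffices, since an arbitrary path can be subdivided and its values at the division points approximated by elements of $\Lg_n(D)$.

Let $x(t) = (1 - t) x_0 + t x_1$. If $x_0^* x_0 \geq \ep^2$, this path will do. Otherwise $r = (\ep^2 - x_0^* x_0)_+ \neq 0$. By functional calculus, there is $f \in D$ with $0 \leq f \leq 1$, $r f = 0$, and $\|x_0 - x_0 f\| \leq 2 \ep$. Since $C([0,1], D)$ is a quotient of $D \rtimes_{\id} \Z$, Lemma~\ref{L:Euclid} gives a nonzero $c \in D$ which is $n$-subordinate to $r$ in $C([0,1], D)$. The same is then true of the function $t \mapsto t (1 - t) c$, which generates the ideal $J = C_0((0,1), D)$.

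As $\Lg_n(D)$ is connected, there is a path $h$ in $\GL_n(D)$ with $h(0) \ee = x_0$ and $h(1) \ee = x_1$. Then $h^{-1} x \in \ee + J^n$. Proposition~\ref{P:Key} gives $g \in \Gamma_n(J)$ with $\|h g \ee f - x f\| < \ep$, and $g(0) = g(1) = 1$. Put $f_s = s + (1 - s) f$. For small $\delta > 0$, the path $h g \ee f_\delta$ lies in $\Lg_n(D)$, stays within $4 \ep$ of $x_0$, and joins $x_0 f_\delta$ to $x_1 f_\delta$. Complete it with the paths $s \mapsto x_i f_s$ for $\delta \leq s \leq 1$, which stay within $3 \ep$ of $x_0$.
\end{proof}

The last construction combines Blackadar's example for $n = 1$ \cite{Bl2} with Villadsen's use of Chern classes~\cite{Vi}.

\begin{thm}\label{T:Sharp}
For every $n \geq 1$ there is an action $\alpha$ of $G = \Z/2\Z$ on a separable unital C*-algebra $A$ such that $\tsr(A) = n$ and $\tsr(A \rtimes_\alpha G) = n + 1$.
\end{thm}

\begin{proof}
We construct an infinite dimensional simple separable unital $D$, with an action $\sigma$ of $G$, such that $\tsr(D) \leq n$, the set $\Lg_n(D)$ is connected, and $\Lg_n(D \rtimes_\sigma G)$ is not. Then take $A = C([0,1], D)$ and $\alpha = \id \otimes \sigma$. Lemma~\ref{L:Path} gives $\tsr(A) \leq n$ and $\tsr(A \rtimes_\alpha G) \geq n + 1$, and Theorem~\ref{T:Gp} forces equality in both.

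\emph{The algebra.} Put $m = n - 1$ and $k_i = 3^i$. Let $L$ denote the dual of the tautological line bundle on any complex projective space. Define manifolds $Y_i$, and bundles $V_i$ of rank $k_i$ over them, by $Y_0 = \C P^m$, $V_0 = L$, and
\[
Y_{i+1} = Y_i \times Y_i \times \C P^{m k_i}, \qquad V_{i+1} = V_i \times V_i \times (\C^{k_i} \otimes L).
\]
Then $Y_i$ has real dimension $2 m k_i$. By induction, the top Chern class satisfies $\mathrm{c}_{k_i}(V_i)^m \neq 0$. Let $E_i$ be the section algebra of $\mathrm{End}(V_i)$, and let $D_i = C(\T, E_i)$. Choose points $(z_i, y_i) \in \T \times Y_i$, identify the fiber of $V_i$ at $y_i$ with $\C^{k_i}$, and define $\varphi_i \colon D_i \to D_{i+1}$ by
\[
\varphi_i(f)(z, y, y', y'') = f(z, y) \oplus f(\bar{z}, y') \oplus \big( f(z_i, y_i) \otimes 1_L \big).
\]
We choose the points so that, for each $i$, the $(z_j, y_j)$ with $j \geq i$ have dense image in $\T \times Y_i$ under the projections to the first factors. Then every nonzero element of $D_i$ becomes full at a later stage, so $D = \varinjlim D_i$ is simple. The noninjective $n k_i \times k_i$ matrices have real codimension $2 m k_i + 2 > \dim(\T \times Y_i)$. By transversality $\tsr(D_i) \leq n$, so $\tsr(D) \leq n$.

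\emph{Connectedness of $\Lg_n(D)$.} The set $\Lg_n(E_i)$ is the space of injective bundle maps $V_i \to V_i^n$. These are the sections of a bundle whose fiber is homotopy equivalent to a complex Stiefel manifold, which is $2 m k_i$-connected and has $\pi_{2 m k_i + 1} = \Z$. The structure group is connected. So obstruction theory (Part~III of~\cite{St}) shows that $\Lg_n(E_i)$ is connected, and that
\[
\pi_1(\Lg_n(E_i), \ee) \cong H^{2 m k_i}(Y_i; \Z),
\]
naturally for automorphisms of $V_i$ covering homeomorphisms of $Y_i$.

Every element of $\Lg_n(D)$ is connected to an element $x$ of some $\Lg_n(D_i)$. We may take $x$ to be a loop in $\Lg_n(E_i)$ based at $\ee$. After its third block is deformed to $\ee$, the loop $\varphi_i(x)$ has class
\[
[x \oplus \ee \oplus \ee] - [\ee \oplus x \oplus \ee] \in \pi_1(\Lg_n(E_{i+1}), \ee).
\]
The two terms are exchanged by the flip of the first two factors of $V_{i+1}$. The flip preserves the orientation of $Y_{i+1}$, so it acts trivially on top cohomology. Hence the class is zero, and $\varphi_i(x)$ is connected to $\ee$.

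\emph{The action.} Define selfadjoint unitaries $s_i \in D_i$ by $s_0 = 1$ and $s_{i+1} = \varphi_i(s_i) (1 \oplus -1 \oplus 1)$. The automorphisms $\mathrm{Ad}(s_i)$ are compatible with the $\varphi_i$, and define $\sigma$. Identify $D_i \rtimes G$ with $D_i \oplus D_i$ by $a + b u \mapsto (a + b s_i, a - b s_i)$. The connecting map sends $(f, f')$ to the pair whose first coordinate is
\[
f(z, y) \oplus f'(\bar{z}, y') \oplus \big( f(z_i, y_i) \otimes 1_L \big),
\]
and whose second coordinate is obtained by exchanging $f$ and $f'$.

Let $P_0 \in M_n(E_0)$ be the projection of $\C^n \otimes L$ onto the trivial line bundle $L^* \otimes L$, and put $P_{i+1} = P_i \oplus P_i \oplus 0$. The range of $P_i$ is trivial of rank $2^i$. Put $g_i = z P_i + 1 - P_i \in M_n(D_i)$. By induction, the image of $(g_0, g_0^*)$ at stage $i$ is $(g_i w_i, g_i^* w_i')$, for some unitaries $w_i, w_i' \in M_n(E_i)$.

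Suppose that $\Lg_n(D \rtimes_\sigma G)$ is connected. Then $(g_0 \ee, g_0^* \ee)$ is connected to $\ee$ at some finite stage $i$. Since $\Lg_n(E_i)$ is connected, $g_i \ee$ is then connected to $\ee$ in $\Lg_n(D_i)$. Let $W$ be the bundle over $\T^2 \times Y_i$ obtained from $V_i^n$ over $[0,1] \times \T \times Y_i$ by gluing the ends with $g_i$. A path from $\ee$ to $g_i \ee$ embeds $V_i$ in $W$, with a complement $K$ of rank $m k_i$. We have
\[
W \cong (H \otimes \mathrm{ran}\, P_i) \oplus \ker P_i,
\]
where $H$ is a line bundle over $\T^2$ whose first Chern class $h$ generates $H^2(\T^2; \Z)$. So the total Chern class of $K$ is $(1 + 2^i h) \, \mathrm{c}(V_i)^m$. In particular,
\[
\mathrm{c}_{m k_i + 1}(K) = 2^i h \, \mathrm{c}_{k_i}(V_i)^m \neq 0.
\]
This is impossible for a bundle of rank $m k_i$.
\end{proof}

\end{document}
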